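\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\hb}{\mathrm H_{\mathrm b}}
\newcommand{\bet}{b_1^{(2)}}
\newcommand{\En}{\mathcal E}
\newcommand{\Fo}{\mathfrak F}
\newcommand{\one}{\mathbf 1}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Relative second bounded cohomology and $\ell^2$-Betti numbers]
{Relative second bounded cohomology of groups with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

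\begin{abstract}
Let $\Ga$ be a countable group with positive first $\ell^2$-Betti number. Let $H$ be a finitely generated subgroup, or more generally a subgroup with finite first $\ell^2$-Betti number. We prove that $\hb^2(\Ga,H;\RR)$ is zero if $H$ has finite index and is infinite dimensional otherwise. For free groups this is due to Pagliantini and Rolli. No negative curvature is required of $\Ga$ and no convexity is required of $H$. The classes are built from electrical networks and random spanning forests.
\end{abstract}

\maketitle

\section{Introduction}

Free groups have been a test case for \emph{bounded cohomology} since the work of Brooks \cite{Brooks} and Gromov \cite{Gromov}. Their real bounded cohomology is now known to be infinite dimensional in every degree $n\geq2$ \cite{MZ}. In degree two the classical proofs count subwords along geodesics, and this method has been carried over to many groups acting on negatively curved spaces.

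\bigskip

The \emph{relative} space $\hb^2(\Ga,H;\RR)$ can be identified with the space of classes on $\Ga$ that restrict to zero on the subgroup $H$. Pagliantini and Rolli \cite{PR} studied it for a non-abelian free group and a subgroup, both of finite rank. They proved that it is non-trivial exactly when $H$ has infinite index. In that case it is infinite dimensional, and it contains a sum of defect spaces isometrically. Huangfu and Wan \cite{HW} extended the dimension statement to Morse subgroups of non-elementary groups acting properly with a contracting element. Related extension theorems for hyperbolically embedded and for stable subgroups are in \cite{FPS,AMST}.

These generalizations replace ``finite rank'' by a convexity condition on $H$, and they need some negative curvature in $\Ga$. We show that neither is needed once the first $\ell^2$-Betti number $\bet(\Ga)$ is positive.

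\begin{thm}\label{thm:main}
Let $\Ga$ be a countable group with $\bet(\Ga)>0$. For a subgroup $H<\Ga$ with $\bet(H)<\infty$, and in particular for every finitely generated subgroup, these conditions are equivalent:
\begin{enumerate}
\item $[\Ga:H]=\infty$.
\item $\hb^2(\Ga,H;\RR)\neq0$.
\item The dimension of $\hb^2(\Ga,H;\RR)$ is the cardinality of the continuum.
\end{enumerate}
\end{thm}

A free group of rank $n\geq1$ has $\bet=n-1$, so for free groups of finite rank the hypotheses are those of \cite{PR}. The theorem also covers all finitely generated subgroups, however distorted, of all groups of deficiency at least two. It applies to the torsion groups of \cite{Osin} and to the simple groups of \cite{OT}. A torsion group has neither contracting elements nor unbounded quasimorphisms, so counting methods are not available there.

Neither hypothesis can be dropped. If $H$ is normal and $\Ga/H$ is amenable, then $\hb^2(\Ga,H;\RR)=0$ by \cite[Section 8.6]{Monod}. This happens for the commutator subgroup of $\mathbb F_2$, where $\bet(H)=\infty$. It also happens for the fibre group of a closed fibred hyperbolic $3$-manifold, where $\Ga$ is hyperbolic and $H$ is finitely generated, but $\bet(\Ga)=0$. Theorem~\ref{thm:main} does not contain the result of \cite{HW}, which applies to many groups with $\bet=0$. We do not know whether the isometric embedding of \cite{PR} exists in our generality.

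Finitely many subgroups can be treated at once.

\begin{thm}\label{thm:family}
Let $\Ga$ be a countable group with $\bet(\Ga)>0$, and let $H_1,\dots,H_p$ be subgroups of infinite index with $\bet(H_i)<\infty$. The bounded $2$-cocycles that vanish on every $H_i$ span an infinite dimensional subspace of $\hb^2(\Ga;\RR)$.
\end{thm}

\begin{cor}\label{cor:qm}
Let $\Ga$ be finitely presented with $\bet(\Ga)>0$, and let $H$ be finitely generated of infinite index. The quasimorphisms on $\Ga$ that vanish on $H$ span an infinite dimensional space modulo homomorphisms and bounded functions.
\end{cor}

\bigskip

Our cocycles come from maps $\phi:\Ga\to\RR^2$. We integrate a bounded function over the triangle with vertices $\phi(gx_0),\phi(gx_1),\phi(gx_2)$ and sum over $g\in\Ga$. The result vanishes on $H$ if the integrand vanishes on the convex hull of the image of every coset. The main task is to find maps for which the sum is bounded and these hulls cover little of the plane.

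To state this precisely, let $\mu$ be a symmetric probability measure on $\Ga$ with full support. The \emph{energy} of $f:\Ga\to\RR$ is
\[
\En(f)=\tfrac12\sum_{x,t\in\Ga}\mu(t)\,\bigl(f(xt)-f(x)\bigr)^2 .
\]
A random family $(u_g)_{g\in\Ga}$ of functions on $\Ga$ is \emph{stationary} if the law of $(u_{\gamma g}(\gamma\,\cdot))_{g}$ does not depend on $\gamma\in\Ga$. We write $\area\phi(x_0,x_1,x_2)$ for the signed area of the triangle with vertices $\phi(x_i)$, and $|Z|$ for the Lebesgue measure of $Z\subset\RR^2$.

\begin{lemma}\label{lem:key}
Let $\Ga,H_1,\dots,H_p$ be as in Theorem~\ref{thm:family}. There are a measure $\mu$ as above, a constant $M$, and a function $u:\Ga\to[0,M]$ with $\En(u)\leq M$ and $u\notin\ell^2(\Ga)+\RR$, such that the following holds. For every $\eps>0$ and all sufficiently large $n$ there is a stationary family of functions $u_g:\Ga\to[0,M]$ of energy at most $M$ with these properties, where $\phi_h=(u_1,u_h)$.
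\begin{enumerate}
\item $\EE\,\En(u_1-u)\leq8M\eps$.
\item For every $h\in\Ga$,
\[
\sup_{x_0,x_1,x_2\in\Ga}\ \sum_{g\in\Ga}\EE\,|\area\phi_h(gx_0,gx_1,gx_2)|<\infty .
\]
\item If $h$ has law $\mu^{*3n}$ and is independent of the family, then the set
\[
Z_h=\bigcup_{i=1}^p\ \bigcup_{Y\in\Ga/H_i}\conv\phi_h(Y)
\]
satisfies $\EE|Z_h|\leq\eps$.
\end{enumerate}
\end{lemma}

The functions $u_g$ are voltages in a random electrical network, and the areas are averages over random spanning trees. Property (ii) holds because three points of a tree have only one centre. Property (iii) comes from an Euler characteristic count, which bounds the branching of the cosets in terms of $\bet(H_i)$.

\medskip

Several ideas are borrowed. Integration over straight triangles is the construction of Barge and Ghys \cite{BG}. Cocycles supported at the centre of a tripod appear in the work of Monod and Shalom \cite{MS1}, who also suggested a link between $\bet$ and second bounded cohomology \cite{MS2}. Lemma~\ref{lem:tree} is a form of Fomin's identity \cite{Fomin} and of the mean projection theorem \cite{KL}. The relation between the free spanning forest and $\bet$ is due to Lyons \cite{Lyons}, and our count of branch points is in the spirit of Burton and Keane \cite{BK}. The hypotheses of Theorem~\ref{thm:main} are those of Gaboriau's theorem on normal subgroups \cite{Gab} and of its extension by Peterson and Thom \cite{PT}.

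\subsection{Structure of the paper}
Section~\ref{sec:bc} collects what we need about relative bounded cohomology, Poisson boundaries and $\ell^2$-Betti numbers. Section~\ref{sec:net} relates areas to spanning trees. In Section~\ref{sec:proof} we prove Lemma~\ref{lem:key} and deduce the other statements from it.

\section{Relative bounded cohomology}\label{sec:bc}

We use homogeneous cochains. Thus $\hb^\ast(\Ga;\RR)$ is the cohomology of the complex of bounded $\Ga$-invariant functions $\Ga^{\ast+1}\to\RR$. The functions vanishing on $H^{\ast+1}$ form a subcomplex, whose cohomology is $\hb^\ast(\Ga,H;\RR)$.

\begin{prop}[{\cite[Section 2]{PR}}]\label{prop:PR}
For every pair $(\Ga,H)$, the space $\hb^2(\Ga,H;\RR)$ is a Banach space and injects into $\hb^2(\Ga;\RR)$. It is zero if $[\Ga:H]<\infty$.
\end{prop}

\subsection{Dimension $2$ and the Poisson boundary}
Let $\Ga$ be countable and non-amenable, and let $\mu$ be symmetric with full support. Left and right convolution by $\mu$ have norm at most some $\varrho<1$ on $\ell^2(\Ga)$. Let $X_l=t_1\cdots t_l$ be the random walk with independent steps of law $\mu$, and let $(B,\nu)$ be its Poisson boundary.

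\begin{prop}\label{prop:boundary}
Let $c\in L^\infty((\Ga\sqcup B)^3)$ be an invariant alternating cocycle. If $c|_{\Ga^3}$ is trivial in $\hb^2(\Ga;\RR)$, then $c=0$ almost everywhere on $B^3$.
\end{prop}
\begin{proof}
The $\Ga$-spaces $\Ga$, $B$ and $\Ga\sqcup B$ are amenable \cite{Zimmer}. The invariant alternating $L^\infty$-cochains on each of them therefore compute $\hb^\ast(\Ga;\RR)$, and the two restriction maps induce isomorphisms \cite[Theorem 7.5.3 and Section 7.2]{Monod}. So $c|_{B^3}$ is the coboundary of an invariant alternating function on $B^2$. That function is zero, because $\Ga$ acts ergodically on $B^2$ \cite{Kai}.
\end{proof}

Functions of finite energy have boundary values \cite{ALP}. We need a quantitative version. Let $w$ be a random function on $\Ga$, defined on a standard probability space $\Omega$, with $\EE\,\En(w)<\infty$. Put $Pf(x)=\sum_t\mu(t)f(xt)$ and
\begin{equation}\label{eq:qr}
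q_t(x)=\|w(xt)-w(x)\|_{L^2(\Omega)},\qquad
q=\Bigl(\sum_t\mu(t)q_t^2\Bigr)^{1/2},\qquad
r=\sum_{l\geq0}P^lq .
\end{equation}
Then $\|q\|_2^2=2\,\EE\,\En(w)$ and $\|r\|_2\leq\|q\|_2/(1-\varrho)$.

\begin{lemma}\label{lem:values}
Almost surely $w$ extends to $B$ by $w(x\xi)=\lim_lw(xX_l)$, where $\xi$ is the boundary point of the walk. For every $x\in\Ga$,
\[
\Bigl\|\int_B|w(x\xi)-w(x)|\,d\nu(\xi)\Bigr\|_{L^2(\Omega)}\leq r(x).
\]
\end{lemma}
\begin{proof}
By Minkowski's inequality, the average over the walk of $|w(xX_{l+1})-w(xX_l)|$ has norm at most $P^lq(x)$ in $L^2(\Omega)$. Summing over $l$ gives the convergence and the estimate. The limit is a shift-invariant function of the path, so it is a function on $B$.
\end{proof}

\subsection{Dimension and $\ell^2$-Betti numbers}\label{sub:dim}
Let a countable group $G$ act on a probability space preserving the measure, and act freely on a countable set $I$. The \emph{density} of an equivariant random weight $m:I\to[0,\infty]$ is $\sum_i\EE\,m(i)$, where $i$ runs over representatives of the orbits. The density of a random subset is that of its indicator function. Redistributing a weight equivariantly does not change its density. This is the mass transport principle \cite[Chapter 8]{LP}.

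The dimension $\dim_G$ of an equivariant random closed subspace of $\ell^2(I)$ is the density of the diagonal of its orthogonal projection. This is the von Neumann dimension over the crossed product. It is additive, it is positive on non-zero subspaces, and it is monotone under equivariant bounded injections. The closed span of an equivariant family of vectors indexed by a set of density $d$ has dimension at most $d$. See \cite{Gab,Luck}.

We use three facts about a countable group $G$. First, $\bet(G)$ is the dimension of $\mathrm H^1(G;\ell^2G)$ over the group von Neumann algebra \cite[Theorem 2.2]{PT}. In particular, the space of cocycles $G\to\ell^2G$ has dimension at most $\bet(G)+1$. Second, $\bet(G)=0$ if $G$ has an infinite amenable normal subgroup \cite[Theorem 7.2]{Luck}. Third, $\bet(G/\Lambda)=|\Lambda|\,\bet(G)$ for a finite normal subgroup $\Lambda$.

\section{Networks and areas}\label{sec:net}

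Fix a symmetric probability measure $\mu$ on $\Ga$ with full support. Our reference for networks and spanning trees is \cite{LP}.

\subsection{Voltages}
\begin{defi}
A \emph{network} over a non-empty set $X\subset\Ga$ consists of the complete graph on $X$, in which the edge $xy$ has conductance $\mu(x^{-1}y)$, together with a set of further vertices called \emph{hubs}. Each hub is joined by edges of conductance $1$ to a non-empty finite list of points of $X$, its \emph{terminals}. Repetitions are allowed, and each point of $X$ meets finitely many such edges.
\end{defi}

A subnetwork consists of a subset of $X$ and of some hubs whose terminals lie in that subset. We write $N-v$ for the network $N$ with the hub $v$ removed, and $c(e)$ for the conductance of an edge $e$.

For a function $f$ on the vertices and an oriented edge $e$, let
\[
\nabla f(e)=\sqrt{c(e)/2}\,\bigl(f(e^+)-f(e^-)\bigr).
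\]
Let $D(N)$ be the Hilbert space of functions with $\En_N(f)=\|\nabla f\|_2^2<\infty$, modulo constants. Via $\nabla$ it is the space of antisymmetric $\ell^2$-functions on the oriented edges that satisfy one linear equation for each cycle. For distinct vertices $x,y$, the \emph{voltage} $u^N_{x,y}\in D(N)$ is defined by
\[
\langle\nabla u^N_{x,y},\nabla f\rangle=f(x)-f(y)\qquad\text{for all }f\in D(N).
\]
We normalize it to vanish at $y$, and put $R_N(x,y)=u^N_{x,y}(x)=\En_N(u^N_{x,y})$. The projection onto $D(N)$ has diagonal entry $c(e)R_N(e^-,e^+)/2$ at $e$.

The resistance $R_N(x,y)$ does not increase when $N$ is enlarged, so it is at most $1/\mu(x^{-1}y)$ for $x,y\in X$. If subnetworks $N_j$ increase to $N$, the projections onto $D(N_j)$ converge strongly to the projection onto $D(N)$, because every cycle lies in some $N_j$. Hence $u^{N_j}_{x,y}\to u^N_{x,y}$ pointwise. The maximum principle for finite networks then gives $0\leq u^N_{x,y}\leq R_N(x,y)$.

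\subsection{Spanning trees}
Let $v$ be a hub of $N$, and let $\tau_a$ be the terminal of an edge $a$ at $v$. A \emph{potential at $v$} is a function
\[
f=u^{N-v}_{\tau_a,\tau_b}+\text{constant},
\]
where $a,b$ are edges at $v$ with distinct terminals. We associate with it the function $\hat f$ on the edges at $v$ given by
\[
\hat f(e)=f(\tau_e)+\one_{e=a}-\one_{e=b}.
\]

Suppose that $N$ is finite. Let $T$ be a random spanning tree, chosen with probability proportional to $\prod_{e\in T}c(e)$. Let $\chi_v(x)$ be the first edge of the path in $T$ from $v$ to $x$.

\begin{lemma}\label{lem:tree}
Let $f,f'$ be potentials at $v$, and put $\phi=(f,f')$ and $\hat\phi=(\hat f,\hat f')$. For $x,x_0,x_1,x_2\in X$,
\begin{equation}\label{eq:mean}
\begin{aligned}
f(x)&=\EE\,\hat f(\chi_v(x)),\\
\area\phi(x_0,x_1,x_2)&=\EE\,\area\hat\phi\bigl(\chi_v(x_0),\chi_v(x_1),\chi_v(x_2)\bigr).
\end{aligned}
\end{equation}
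\end{lemma}
\begin{proof}
Split $v$ into one \emph{root} for each of its edges, and regard $\hat f$ as a function on the roots. The Laplacian of $f$ in $N-v$ is $\one_{\tau_a}-\one_{\tau_b}$, and the edges to the roots cancel it. So $f$ is the harmonic extension of $\hat f$.

Let $J'$ and $J$ be the signed incidence matrices of the edges with the roots and with the other vertices, respectively. Let $C$ be the diagonal matrix of conductances. Harmonic extension is given by the matrix $K=-(J^{\mathsf T}CJ)^{-1}J^{\mathsf T}CJ'$. A maximal square submatrix $J_T$ of $J$ has determinant $\pm1$ if its set of rows $T$ is a spanning tree of $N$, and has determinant $0$ otherwise. For a spanning tree, $K_T=-J_T^{-1}J'_T$ extends functions constantly along the edges of $T$, so $(K_T\hat f)(x)=\hat f(\chi_v(x))$.

Let $U$ be a matrix of indeterminates. The Cauchy--Binet formula for $\det\bigl(J^{\mathsf T}C(J-J'U)\bigr)$ gives
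\[
\det(1+KU)=\EE\det(1+K_TU).
\]
The minors of $U$ are linearly independent polynomials, and their coefficients in $\det(1+KU)$ are the minors of $K$. So every minor of $K$ is the expectation of the corresponding minor of $K_T$. The minors of size one give the first identity. Twice the area is the determinant of the values of $1,f,f'$ at $x_0,x_1,x_2$, so the minors of size three give the second.
\end{proof}

\begin{cor}\label{cor:tripod}
Let $N$ be any network, let $s\neq1$, and put $M=1+1/\mu(s)$. At each hub $v$ let $\phi_v$ be a pair of potentials, each of the form $u^{N-v}_{z,zs}$. Then, for all $x_0,x_1,x_2\in X$,
\[
\sum_v|\area\phi_v(x_0,x_1,x_2)|\leq2M^2 .
\]
\end{cor}
\begin{proof}
By the convergence of voltages and Fatou's lemma we may assume that $N$ is finite. Each $\hat\phi_v$ takes values in $[-M,M]^2$, and a triangle in this square has area at most $2M^2$. The triangle on the right of \eqref{eq:mean} is degenerate unless the three edges $\chi_v(x_i)$ are distinct. For a given tree this happens for at most one $v$.
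\end{proof}

\subsection{The free spanning forest}
Let $N$ be any network. Along an exhaustion by finite subnetworks, the random spanning trees converge in law to the \emph{free spanning forest} $\Fo$ of $N$. Its law does not depend on the exhaustion, and $\PP(e\in\Fo)=c(e)R_N(e^-,e^+)$. These facts follow from the transfer current theorem and the convergence of the projections noted above, so they do not require local finiteness; see \cite[Chapters 4 and 10]{LP}.

Fix a non-empty set $Y\subset X$. An edge is \emph{live at} a vertex $w$ if it is the first edge of a simple path in $\Fo$ that starts at $w$ and either is infinite or ends in $Y$. Let $d(w)$ be the number of edges that are live at $w$.

\begin{lemma}\label{lem:live}
Almost surely $d(w)\geq1$ for every vertex $w\notin Y$. For each hub $v$, the forest can be coupled with a random map $\chi_v$ from $Y$ to the edges live at $v$, in such a way that \eqref{eq:mean} holds for all points of $Y$ and all potentials at $v$.
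\end{lemma}
\begin{proof}
Fix $w\notin Y$ and $x\in Y$. Consider the path from $w$ to $x$ in the random spanning tree of a finite subnetwork. Suppose that it leaves a vertex $z\in X$ by the edge $e$. Replacing $e$ by the edge $zx$ gives a spanning tree, and for fixed $z$ and $e$ this operation is injective. So the event has probability at most $c(e)/\mu(z^{-1}x)$.

The conductances at $z$ are summable and hubs have finite degree. By induction on $l$, the laws of the first $l$ edges of the path are therefore tight along the exhaustion. After passing to a subsequence, the tree and the paths from $w$ to all points of $Y$ converge jointly in law. The limit path associated with $x$ is a simple path in $\Fo$ that is infinite or ends at $x$. Its first edge is live at $w$. For $w=v$ call this edge $\chi_v(x)$. The identities \eqref{eq:mean} pass to the limit, since $v$ has finitely many edges and the voltages converge.
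\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first prove Lemma~\ref{lem:key}. Let $\Ga,H_1,\dots,H_p$ be as in its statement. In particular, $\Ga$ is non-amenable.

\subsection{A random network}\label{sub:random}
Since $\bet(\Ga)>0$, some cocycle with values in the right regular representation is not a coboundary. It has the form $t\mapsto F(\,\cdot\,t)-F$ for a function $F\notin\ell^2(\Ga)+\RR$. Choose a symmetric $\mu$ with full support that decays so fast that $\En(F)<\infty$.

Let $N^0$ be the network over $\Ga$ without hubs, so that $\En_{N^0}=\En$. By non-amenability, $\ell^2(\Ga)$ is a closed invariant subspace of $D(N^0)$. It is proper, because it does not contain $F$. The voltages span a dense subspace of $D(N^0)$, so there is $s\neq1$ with
\[
u:=u^{N^0}_{1,s}\notin\ell^2(\Ga)+\RR .
\]
Put $M=1+1/\mu(s)$.

Let $\eps>0$, and let $k,n$ be positive integers. A \emph{shape} is a tuple $\sigma=(o,h_1,\dots,h_{2k})$ of elements of $\Ga$. A \emph{random shape} has independent entries of law $\mu^{*n}$, and we denote its law by $\pi$. For a shape we put
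\[
o_i=1\quad(i\leq k),\qquad o_i=o\quad(i>k),\qquad z_i=o_ih_i .
\]
The points $z_i$ thus form two groups, with centres $1$ and $o$.

Take a Poisson point process on $\Ga\times\Ga^{2k+1}\times[0,\eps/k]$ whose intensity is the product of counting measure, $\pi$ and Lebesgue measure. For each of its points $(\gamma,\sigma,\cdot)$, add to $N^0$ a hub \emph{based at} $\gamma$ with the $4k$ terminals
\[
\gamma z_i,\ \gamma z_is\qquad(1\leq i\leq2k).
\]
The expected number of new edges at a point of $\Ga$ is $4\eps$. We obtain a random network $N$ whose law is $\Ga$-invariant. Number the hubs with a given base according to their last coordinate. Then the vertices and the oriented edges of $N$ lie in fixed free $\Ga$-sets, so Subsection~\ref{sub:dim} applies.

The Mecke formula \cite[Theorem 4.1]{LaPe} says that, for non-negative measurable $\Psi$,
\begin{equation}\label{eq:mecke}
\EE\sum_{\text{hubs }v}\Psi(\gamma_v,\sigma_v,N-v)=\frac\eps k\sum_{\gamma\in\Ga}\EE\,\Psi(\gamma,\sigma,N).
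\end{equation}
Here $\gamma_v$ and $\sigma_v$ are the base and the shape of $v$. On the right, $\sigma$ is a random shape independent of $N$.

We define $u_g$ to be the restriction of $u^N_{g,gs}$ to $\Ga$. This is a stationary family of functions with values in $[0,M]$ and energy at most $M$.

\subsection{The branching of a subgroup}
Let $H$ be one of the subgroups $H_i$, and put $b=\bet(H)$. Fix a set $\mathcal R\ni1$ of representatives for $H\backslash\Ga$. For a finite set $\Phi$ with $1\in\Phi\subset\mathcal R$, let $N_\Phi$ be the subnetwork of $N$ over $H\Phi$ that contains the hubs whose base and terminals lie in $H\Phi$. Its law is $H$-invariant, and its vertex set has finite density $\vartheta$ with respect to $H$.

\begin{lemma}\label{lem:dim}
We have $\dim_HD(N_\Phi)\leq b+\vartheta$. For the network $N^0_\Phi$ over $H\Phi$ without hubs, we have $\dim_HD(N^0_\Phi)\leq b+|\Phi|$.
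\end{lemma}
\begin{proof}
Let $D(H)$ be the space attached to the network over $H$ without hubs. The map sending $f$ to $t\mapsto f(\,\cdot\,t)-f$ embeds it as a module in the space of cocycles $H\to\ell^2H$. So $\dim_HD(H)\leq b+1$.

Choose one oriented edge at each vertex outside $H$. At a point $hy$ with $h\in H$ and $y\in\Phi\setminus\{1\}$, take the edge to $h$. At a hub, take its first edge. The set $I$ of these edges has density $\vartheta-1$. A function is determined up to a constant by its gradient on $I$ and on the edges within $H$. Hence there is an equivariant bounded injection $D(N_\Phi)\to D(H)\oplus\ell^2(I)$. The same argument applies to $N^0_\Phi$.
\end{proof}

\begin{lemma}\label{lem:gap}
Convolution by $\mu$ has norm less than $1$ on $\ell^2(\Ga/H)$.
\end{lemma}
\begin{proof}
Since $\ell^2(\Ga)$ is a proper closed subspace of $D(N^0)$, we have $\dim_\Ga D(N^0)>1$. So there is a finite set $S\subset\Ga\setminus\{1\}$ with
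\[
\beta:=\tfrac12\sum_{t\in S}\mu(t)R_{N^0}(1,t)>1 .
\]
Resistances in $N^0_\Phi$ are at least those in $N^0$. By Lemma~\ref{lem:dim},
\[
\beta\cdot|\{y\in\Phi: yS\subset H\Phi\}|\leq\dim_HD(N^0_\Phi)\leq b+|\Phi| .
\]
Suppose that the norm is $1$. As $\mu$ has full support, $H\backslash\Ga$ then carries an invariant mean. The action is transitive on an infinite set, so the mean vanishes on finite sets. There are thus F\o lner sets avoiding any given finite set, and disjoint unions give arbitrarily large F\o lner sets. After adding the trivial coset, these contradict the displayed inequality.
\end{proof}

From now on $\varrho<1$ bounds the norm of $\mu$ on $\ell^2(\Ga)$ and on every $\ell^2(\Ga/H_i)$.

Let $\sigma$ be a random shape independent of $N$. For $1\leq i,j\leq2k$ and a non-empty set $Y\subset\Ga$, put
\[
f_i=u_{z_i}-u_{z_i}(o_i),\qquad\|f_i\|_Y=\sup_Y|f_i|,\qquad
a_{ij}(Y)=|\conv\,(f_i,f_j)(Y)|,
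\]
\[
\mathcal A(Y)=\sum_i\max_ja_{ij}(Y)+\Bigl(\sum_i\|f_i\|_Y-3M\Bigr)_+ .
\]
Let $\mathcal G$ be the event that $|f_i(z_j)|<1/(2k)$ and $|f_i(z_js)|<1/(2k)$ whenever $i\neq j$. The essential feature of the next bound is that it is linear in $k$.

\begin{lemma}\label{lem:branch}
We have
\[
\EE\Bigl[\one_{\mathcal G}\sum_{Y\in\Ga/H}\mathcal A(Y)\Bigr]\leq66M^2(b+1)\,\frac k\eps .
\]
\end{lemma}
\begin{proof}
\emph{Counting branch points.} Let $\Fo$ be the free spanning forest of $N_\Phi$, and define live edges with respect to the set $H$. The joint law of $N_\Phi$ and $\Fo$ is $H$-invariant. By the formula for $\PP(e\in\Fo)$ and Lemma~\ref{lem:dim}, the oriented edges of $\Fo$ have density $2\dim_HD(N_\Phi)\leq2(b+\vartheta)$.

Let each edge of $\Fo$ share a mass of $2$ equally among the endpoints at which it is live. A vertex $w\notin H$ receives at least $d(w)$, and $d(w)\geq1$ by Lemma~\ref{lem:live}. If $d(w)=1$, the live edge is not live at its other endpoint, since a path entering $w$ along it would have to leave by a second live edge. So $w$ always receives at least $\max\{d(w),2\}$. The vertices outside $H$ have density $\vartheta-1$, and mass transport gives
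\begin{equation}\label{eq:euler}
\EE\sum_{v}(d(v)-2)_+\leq2(b+1),
\end{equation}
where $v$ runs over the hubs of $N_\Phi$ based in $\mathcal R$.

\emph{Estimates at one hub.} For a hub $v$, define $f_i$, $\mathcal A$ and $\mathcal G$ using the network $N-v$ and the shape $\sigma_v$ translated by $\gamma_v$. Denote the last two by $\mathcal A_v$ and $\mathcal G_v$. Fix $N$ and a hub $v$ for which $\mathcal G_v$ holds. If $\Phi$ is large, we can make the same definitions in $N_\Phi-v$. By the convergence of voltages, the strict inequalities defining $\mathcal G_v$ then still hold. We work with these functions $f_i$, which are potentials at $v$ in $N_\Phi$.

Let $w_i$ be the maximum of $|\hat f_i|$ over the edges live at $v$, and write $d=d(v)$. We always have $w_i\leq M$. Moreover $w_i<1/(2k)$ unless one of the two edges defining $f_i$ is live. Hence
\[
\sum_iw_i\leq Md+1\leq M(d+1).
\]
Write $\EE'$ for expectation with $N$ fixed, and put $\Delta=\EE'(d-2)_+$. Lemma~\ref{lem:live} gives $\|f_i\|_H\leq\EE'w_i$, so
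\[
\sum_i\|f_i\|_H\leq3M+M\Delta .
\]
A triangle in $[-w_i,w_i]\times[-M,M]$ has area at most $2Mw_i$. By Lemma~\ref{lem:live} again, every triangle with vertices in $(f_i,f_j)(H)$ has area at most $2M\,\EE'[w_i\one_{d\geq3}]$. The area of the convex hull of a planar set is at most four times the supremum of the areas of the triangles it spans. Since $d+1\leq4(d-2)$ for $d\geq3$, we get
\[
\sum_i\max_ja_{ij}(H)\leq8M^2\,\EE'[(d+1)\one_{d\geq3}]\leq32M^2\Delta .
\]
So the quantity $\mathcal A_v(H)$, computed in $N_\Phi-v$, is at most $33M^2\Delta$.

\emph{Passing to the limit.} Let $\Phi$ increase to $\mathcal R$. The quantity $\mathcal A$ is lower semicontinuous under pointwise convergence of the $f_i$. Fatou's lemma and \eqref{eq:euler} give
\[
\EE\sum_{\gamma_v\in\mathcal R}\one_{\mathcal G_v}\mathcal A_v(H)\leq66M^2(b+1).
\]
By \eqref{eq:mecke} and the invariance of $N$, the left side equals
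\[
\frac\eps k\sum_{\gamma\in\mathcal R}\EE\bigl[\one_{\mathcal G}\,\mathcal A(\gamma^{-1}H)\bigr].
\]
The cosets $\gamma^{-1}H$ run once through $\Ga/H$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We use the family $(u_g)$ of Subsection~\ref{sub:random}. Properties (i) and (ii) hold for all $k$ and $n$. We choose these parameters in the proof of (iii).

(i) Put $R^0=R_{N^0}(1,s)$ and $R=R_N(1,s)$. The inner product of $u$ and $u_1$ in $D(N^0)$ is $R$, and $\En(u_1)\leq R$. Therefore $\En(u_1-u)\leq R^0-R$.

Let $\mathcal K$ be the direct sum of $D(N^0)$ and of the antisymmetric $\ell^2$-functions on the new edges. The subspace $D(N)\subset\mathcal K$ is defined by at most one equation for each new edge, namely that this edge and the first edge of its hub assign the same value to the hub. Hence $\dim_\Ga(\mathcal K\ominus D(N))\leq4\eps$. The projection onto this space has diagonal entry $\mu(s)(R^0-R)/2$ at the edge from $1$ to $s$. So $\EE(R^0-R)\leq8M\eps$.

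(ii) Apply Corollary~\ref{cor:tripod} to the potentials with indices $1$ and $k+1$ at each hub. By \eqref{eq:mecke},
\[
\frac\eps k\sum_{\gamma\in\Ga}\EE\,|\area\,(u_{\gamma z_1},u_{\gamma z_{k+1}})(x_0,x_1,x_2)|\leq2M^2 .
\]
The event $\{z_1=1,\ z_{k+1}=h\}$ has positive probability and is independent of $N$. Restricting to it and using stationarity gives (ii).

(iii) We first show that $\PP(\mathcal G)\to1$ as $n\to\infty$ with $k$ fixed. Define $q_t$ and $q$ by \eqref{eq:qr} for $w=u_1$, so that $\|q\|_2\leq\sqrt{2M}$. For $i\neq j$, the variable $f_i(z_j)$ has the law of $u_1(h_i^{-1}y)-u_1(h_i^{-1})$, where $y=o_i^{-1}z_j$. The element $y$ is a product of at most $2n$ independent steps of law $\mu$, and is independent of $h_i$. Each step contributes at most $\|\mu^{*n}\|_2\|q\|_2\leq\varrho^n\sqrt{2M}$ to the expected absolute value. A further step $s$ contributes at most $\sqrt M$ times this bound, because $q_s\leq\sqrt M\,q$. The claim follows from Markov's inequality.

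Let $Y$ run over the disjoint union of the coset spaces of $H_1,\dots,H_p$. Put
\begin{gather*}
A(Y)=\frac1k\sum_i\max_ja_{ij}(Y),\\
\alpha_1(Y)=\frac1k\Bigl(\sum_{i\leq k}\|f_i\|_Y-3M\Bigr)_+,\qquad
\alpha_2(Y)=\frac1k\Bigl(\sum_{i>k}\|f_i\|_Y-3M\Bigr)_+ .
\end{gather*}
Then $A+\alpha_1+\alpha_2\leq\mathcal A/k$. For $L>0$, let $\mathcal G_L$ be the event that $\mathcal G$ holds and $\sum_Y(A+\alpha_1+\alpha_2)(Y)\leq L$. By Lemma~\ref{lem:branch} there is a constant $C_\eps$, independent of $k$ and $n$, with
\[
\PP(\mathcal G_L^c)\leq\PP(\mathcal G^c)+C_\eps/L .
\]

Next we show that $\alpha_1$ and $\alpha_2$ are unlikely to be large on the same coset. Let $\alpha_l'$ be equal to $\alpha_l$ if $\sum_Y\alpha_l(Y)\leq L$, and to $0$ otherwise. Put $\bar\alpha(Y)=(\EE\,\alpha_1'(Y)^2)^{1/2}$. Since $\alpha_1\leq M$, we have $\|\bar\alpha\|_2^2\leq ML$. Conditionally on the centre $o$, the variables $\alpha_1'(Y)$ and $\alpha_2'(Y)$ have $L^2$-norms $\bar\alpha(Y)$ and $\bar\alpha(o^{-1}Y)$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:gap} give
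\[
\EE\sum_Y\alpha_1'(Y)\alpha_2'(Y)\leq\EE\sum_Y\bar\alpha(Y)\bar\alpha(o^{-1}Y)\leq\varrho^nML .
\]
Consequently
\begin{equation}\label{eq:min}
\EE\Bigl[\one_{\mathcal G_L}\sup_Y\min\{\alpha_1(Y),\alpha_2(Y)\}\Bigr]\leq(\varrho^nML)^{1/2}.
\end{equation}

For $i\leq k<j$, let $Z_{ij}=\bigcup_Y\conv\,(f_i,f_j)(Y)$. The element $z_i^{-1}z_j=h_i^{-1}oh_j$ has law $\mu^{*3n}$. So $\EE|Z_{ij}|$ is the number $\EE|Z_h|$ that we have to estimate.

Fix $\theta>0$. The cosets with $\|f_i\|_Y\leq\theta$ or $\|f_j\|_Y\leq\theta$ have their hulls in the $\theta$-neighbourhood of the axes of $[-M,M]^2$. Hence
\[
|Z_{ij}|\leq8M\theta+\frac1\theta\sum_Ya_{ij}(Y)\min\{\|f_i\|_Y,\|f_j\|_Y\}.
\]
Average over the $k^2$ pairs $i\leq k<j$. The average of $a_{ij}(Y)\|f_j\|_Y$ is at most $A(Y)(\alpha_2(Y)+3M/k)$. The average of $a_{ij}(Y)\|f_i\|_Y$ satisfies the same bound with $\alpha_1$. We use \eqref{eq:min} on $\mathcal G_L$, and the trivial bound $|Z_{ij}|\leq M^2$ on its complement. This gives
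\[
\EE|Z_h|\leq8M\theta+M^2\Bigl(\frac{C_\eps}L+\PP(\mathcal G^c)\Bigr)
+\frac L\theta\Bigl(\frac{3M}k+(\varrho^nML)^{1/2}\Bigr).
\]
Choose $\theta$ small, then $L$ large, and then $k$ large. The right side is then at most $\eps$ for all sufficiently large $n$.
\end{proof}

\subsection{Non-triviality of the classes}
We have to exclude cancellation between the triangles attached to different $g\in\Ga$. The following lemma is used for this.

\begin{lemma}\label{lem:icc}
Suppose that all non-trivial conjugacy classes of $\Ga$ are infinite. For $g,y,y'\in\Ga$ with $g\neq1$, the probabilities $\PP(X_l^{-1}gX_l=y)$ and $\PP(X_lyX_l=y')$ tend to $0$ as $l\to\infty$.
\end{lemma}
\begin{proof}
If a subgroup $G$ has infinite index, then $\ell^2(\Ga/G)$ has no non-zero invariant vector, and the powers of $\mu$ tend strongly to $0$ on it. So the probability that $X_l$ lies in a given coset of $G$ tends to $0$. This applies to the centralizer of any non-trivial element, and proves the first claim.

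The second event says that $(X_ly)^2=y'y$. If $y'y\neq1$, it forces $X_ly$ into the centralizer of $y'y$, and we are done. Suppose that $y'y=1$. Fix $j$, and write $X_ly=X_jW$ with $W$ independent of $X_j$. Let $X_j'$ be a further independent copy of $X_j$. By the Cauchy--Schwarz inequality, the square of our probability is at most
\[
\PP\bigl((X_jW)^2=(X_j'W)^2=1\bigr).
\]
On this event $X_jW$ conjugates $X_j'X_j^{-1}$ to its inverse. For given values $X_j\neq X_j'$, this confines $W$ to a coset of a subgroup of infinite index. So the upper limit of the displayed probability is at most $\PP(X_j=X_j')$, which tends to $0$ as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
The elements with finite conjugacy class form an amenable normal subgroup $\Lambda$, which is finite because $\bet(\Ga)>0$. The hypotheses pass to $\Ga/\Lambda$ and to the images of the $H_i$. Moreover, pulling back along $\Ga\to\Ga/\Lambda$ is an isomorphism in real bounded cohomology \cite[Section 8.5]{Monod}. So we may assume that $\Lambda$ is trivial.

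Let $\mu,M,u$ be given by Lemma~\ref{lem:key}. Put
\[
\kappa=\iint|u(\xi)-u(\eta)|\,d\nu(\xi)\,d\nu(\eta).
\]
If $u$ were constant on $B$, then Lemma~\ref{lem:values} would give $u\in\ell^2(\Ga)+\RR$. Hence $\kappa>0$.

Let $\mathcal C$ be the space of invariant alternating cocycles in $L^\infty((\Ga\sqcup B)^3)$ that vanish on every $H_i^3$. Suppose that the theorem is false. By Proposition~\ref{prop:boundary}, the restrictions of the elements of $\mathcal C$ to $B^3$ then form a finite dimensional space. So there is a constant $\lambda$ with
\begin{equation}\label{eq:norms}
\|c\|_{L^\infty(B^3)}\leq\lambda\,\|c\|_{L^1(B^3,\nu^3)}\qquad\text{for all }c\in\mathcal C .
\end{equation}

Let $0<\eps<1$, let $n$ be large, and take the family $(u_g)$ of Lemma~\ref{lem:key}, defined on a standard probability space $\Omega$. Put $m=3n$, and define $q_t,q,r$ by \eqref{eq:qr} for $w=u_1$. Below, $C$ denotes constants independent of $\eps$ and $n$, and $o(1)$ refers to $n\to\infty$ with $\eps$ fixed. Note that $\|r\|_2\leq C$.

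\medskip
\emph{The cocycles.} Fix $h\in\Ga$, and extend $\phi_h$ to $\Ga\sqcup B$. Let $\psi:\Omega\times\RR^2\to[-1,1]$ be measurable and zero on the random set $Z_h$. Define
\[
c_\psi(x_0,x_1,x_2)=\sum_{g\in\Ga}\EE\int_{[\phi_h(gx_0),\phi_h(gx_1),\phi_h(gx_2)]}\psi ,
\]
where the integral is taken over the oriented triangle. By Lemma~\ref{lem:key}(ii) the series converges absolutely and is uniformly bounded on $\Ga^3$. By Fatou's lemma the same holds almost everywhere on $(\Ga\sqcup B)^3$. Each term is an alternating cocycle, and the sum is invariant. If $x_0,x_1,x_2\in H_i$, all the triangles lie in $Z_h$. Thus $c_\psi\in\mathcal C$.

For $\mathbf x\in B^3$, put $S_g(\mathbf x)=\EE\,|\area\phi_h(g\mathbf x)|$. We have $c_\psi(\mathbf x)=\langle\psi,W_{\mathbf x}\rangle$, where $W_{\mathbf x}\in L^1(\Omega\times\RR^2)$ is the sum of the signed indicator functions of the triangles. The norm of $W_{\mathbf x}$ on the complement of $Z_h$ is at least
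\[
S_1(\mathbf x)-\sum_{g\neq1}S_g(\mathbf x)-\EE|Z_h| .
\]
Since $L^1(\Omega\times\RR^2)$ is separable, this norm is the supremum of $c_\psi(\mathbf x)$ over a countable set of functions $\psi$ that does not depend on $\mathbf x$. So \eqref{eq:norms} gives, for almost every $\mathbf x$,
\begin{equation}\label{eq:final}
S_1(\mathbf x)-\sum_{g\neq1}S_g(\mathbf x)-\EE|Z_h|\leq\lambda\sum_{g}\int_{B^3}S_g\,d\nu^3 .
\end{equation}
We now take $h=X_m$ and $\mathbf x=(\xi_0,\xi_1,h\xi_2)$, where the $\xi_a$ have law $\nu$ and all choices are independent. This is allowed because $\nu$ is quasi-invariant. We estimate the average of each term of \eqref{eq:final}. By Lemma~\ref{lem:key}(iii), the average of $\EE|Z_h|$ is at most $\eps$.

\medskip
\emph{The right side.} For any three points $y_0,y_1,y_2$ and any $g\in\Ga$,
\begin{equation}\label{eq:expand}
|\area\phi_h(y_0,y_1,y_2)|\leq\tfrac12\sum_{a\neq a'}|u_1(y_a)-u_1(g)|\,|u_h(y_{a'})-u_h(g)| .
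\end{equation}
Take $y_a=g\xi_a$. Integrate first over the independent points $\xi_a$, and then apply the Cauchy--Schwarz inequality on $\Omega$. Lemma~\ref{lem:values} and stationarity give $\int S_g\,d\nu^3\leq3r(g)r(h^{-1}g)$. So the average of the right side of \eqref{eq:final} is at most $3\lambda\varrho^m\|r\|_2^2=o(1)$.

\medskip
\emph{The terms with $g\neq1$.} Apply \eqref{eq:expand} to the triple $g\mathbf x$, and subdivide the passage from $g$ to $gh\xi_2$ at the points $gX_1,\dots,gX_m$. Put $q^{(l)}=q_{t_{l+1}}$ for $l<m$, and $q^{(m)}=r$. Arguing as before, we find that the average of $\sum_{g\neq1}S_g(\mathbf x)$ is at most
\[
Q_m=\EE\sum_{g\neq1}\Bigl(r(g)r(h^{-1}g)+\sum_{l=0}^m\bigl[r(g)\,q^{(l)}(h^{-1}gX_l)+r(h^{-1}g)\,q^{(l)}(gX_l)\bigr]\Bigr),
\]
where the expectation is over the walk. We regard $Q_m$ as a quadratic form in the vector $\mathbf v=(r,(q_t)_t)$ of the Hilbert space $\ell^2(\Ga)\oplus L^2(\mu;\ell^2(\Ga))$.

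The first term contributes at most $\varrho^m\|r\|_2^2$. In the term with index $l$, average first over the steps $t_{l+2},\dots,t_m$. They occur only in $h^{-1}$, so this is a convolution by a power of $\mu$. By the Cauchy--Schwarz inequality, this term contributes at most
\begin{equation}\label{eq:geom}
2\varrho^{\max\{m-l-1,0\}}\,\|r\|_2\;\EE\|q^{(l)}\|_2 .
\end{equation}
Hence the forms $Q_m$ are uniformly bounded.

We claim that $Q_m(\mathbf v)\to0$ for every fixed vector $\mathbf v$. By uniform boundedness we may assume that $\mathbf v$ is finitely supported. By \eqref{eq:geom} and dominated convergence, it suffices to treat the term with $l=m-j$ for fixed $j$ and for fixed values of the last $j$ steps. Then $h=X_ly$ with $y$ fixed. The first product in the bracket vanishes unless both $g$ and $X_l^{-1}gX_l$ lie in fixed finite sets. The second vanishes unless $g=X_ly'$, where both $y'$ and $X_ly'X_l$ lie in fixed finite sets. As $g\neq1$, the claim follows from Lemma~\ref{lem:icc}.

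By Lemma~\ref{lem:key}(i) and the triangle inequality, our vector $\mathbf v$ is within $C\sqrt\eps$ of the vector obtained from \eqref{eq:qr} for $w=u$. That vector does not depend on $n$. So the average of $\sum_{g\neq1}S_g(\mathbf x)$ is at most $C\sqrt\eps+o(1)$.

\medskip
\emph{The term with $g=1$.} Twice the signed area of $\phi_h(\mathbf x)$ equals
\begin{multline*}
\bigl(u_1(\xi_1)-u_1(\xi_0)\bigr)\bigl(u_h(h\xi_2)-u_h(\xi_0)\bigr)\\
-\bigl(u_h(\xi_1)-u_h(\xi_0)\bigr)\bigl(u_1(h\xi_2)-u_1(\xi_0)\bigr).
\end{multline*}
By Lemma~\ref{lem:values}, the second product has mean absolute value at most $2M\,\EE\,r(h^{-1})\leq2M\varrho^m\|r\|_2=o(1)$.

For the first product, apply Lemma~\ref{lem:values} to $u_1-u$ and to $u_h(h\,\cdot)-u$, which have the same law. By Lemma~\ref{lem:key}(i), up to errors of mean absolute value at most $C\sqrt\eps$, the two factors are $u(\xi_1)-u(\xi_0)$ and $u(\xi_2)-\zeta$, where
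\[
\zeta=u(1)-u_h(h)+u_h(\xi_0).
\]
All these quantities are bounded by $3M$. The number $\zeta$ does not depend on $\xi_2$, and $\int|u(\xi_2)-\zeta|\,d\nu(\xi_2)\geq\kappa/2$ by the triangle inequality. So the average of $S_1(\mathbf x)$ is at least $\kappa^2/4-C\sqrt\eps-o(1)$.

\medskip
Inserting these estimates into \eqref{eq:final} and letting $n\to\infty$ gives $\kappa^2/4\leq C\sqrt\eps+\eps$. This is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (iii) implies (ii), and (ii) implies (i) by Proposition~\ref{prop:PR}. Assume (i). By Theorem~\ref{thm:family} the Banach space $\hb^2(\Ga,H;\RR)$ is infinite dimensional, so its dimension is at least the cardinality of the continuum. It is not larger, because $\Ga$ is countable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qm}]
The spaces $\mathrm H^1(H;\RR)$ and $\mathrm H^2(\Ga;\RR)$ are finite dimensional, and hence so is $\mathrm H^2(\Ga,H;\RR)$. By Theorem~\ref{thm:main}, the comparison map $\hb^2(\Ga,H;\RR)\to\mathrm H^2(\Ga,H;\RR)$ has infinite dimensional kernel. This kernel consists of the classes of quasimorphisms that vanish on $H$ \cite[Section 3]{PR}. It injects into $\hb^2(\Ga;\RR)$ by Proposition~\ref{prop:PR}, and there homomorphisms and bounded functions give the zero class.
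\end{proof}

\begin{thebibliography}{99}

\bibitem{ALP} A. Ancona, R. Lyons and Y. Peres, \emph{Crossing estimates and convergence of Dirichlet functions along random walk and diffusion paths}, Ann. Probab. \textbf{27} (1999).

\bibitem{AM­ST-placeholder}\label{unused}\vspace{-\baselineskip}\phantom{.}

\bibitem{AMST} Y. Antol\'in, M. Mj, A. Sisto and S. J. Taylor, \emph{Intersection properties of stable subgroups and bounded cohomology}, arXiv:1612.07227.

\bibitem{BG} J. Barge and \'E. Ghys, \emph{Surfaces et cohomologie born\'ee}, Invent. Math. \textbf{92} (1988).

\bibitem{Brooks} R. Brooks, \emph{Some remarks on bounded cohomology}, Ann. of Math. Stud. \textbf{97}, Princeton Univ. Press, 1981.

\bibitem{BK} R. M. Burton and M. Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. \textbf{121} (1989).

\bibitem{Fomin} S. Fomin, \emph{Loop-erased walks and total positivity}, Trans. Amer. Math. Soc. \textbf{353} (2001).

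\bibitem{FPS} R. Frigerio, M. B. Pozzetti and A. Sisto, \emph{Extending higher-dimensional quasi-cocycles}, J. Topol. \textbf{8} (2015).

\bibitem{Gab} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002).

\bibitem{Gromov} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982).

\bibitem{HW} Z. Huangfu and R. Wan, \emph{Relative bounded cohomology on groups with contracting elements}, arXiv:2409.20348.

\bibitem{Kai} V. A. Kaimanovich, \emph{Double ergodicity of the Poisson boundary and applications to bounded cohomology}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem{KL} A. Kassel and T. L\'evy, \emph{On the mean projection theorem for determinantal point processes}, ALEA \textbf{20} (2023).

\bibitem{LaPe} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge Univ. Press, 2018.

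\bibitem{Luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{Lyons} R. Lyons, \emph{Random complexes and $\ell^2$-Betti numbers}, J. Topol. Anal. \textbf{1} (2009).

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge Univ. Press, 2016.

\bibitem{Monod} N. Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. \textbf{1758}, Springer, 2001.

\bibitem{MS1} N. Monod and Y. Shalom, \emph{Negative curvature from a cohomological viewpoint and cocycle superrigidity}, C. R. Math. Acad. Sci. Paris \textbf{337} (2003).

\bibitem{MS2} N. Monod and Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. \textbf{164} (2006).

\bibitem{MZ} N. Monod and Z. Zhou, \emph{Johnson's dimension problem, bounded cohomology of free groups, and a convex splitting}, arXiv:2612.34396.

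\bibitem{Osin} D. Osin, \emph{$L^2$-Betti numbers and non-unitarizable groups without free subgroups}, Int. Math. Res. Not. (2009).

\bibitem{OT} D. Osin and A. Thom, \emph{Normal generation and $\ell^2$-Betti numbers of groups}, Math. Ann. \textbf{355} (2013).

\bibitem{PR} C. Pagliantini and P. Rolli, \emph{Relative second bounded cohomology of free groups}, Geom. Dedicata \textbf{175} (2015); arXiv:1407.4053.

\bibitem{PT} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011).

\bibitem{Zimmer} R. J. Zimmer, \emph{Amenable ergodic group actions and an application to Poisson boundaries of random walks}, J. Funct. Anal. \textbf{27} (1978).

\end{thebibliography}

\end{document}
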